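\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,stmaryrd,eucal}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\P{\mathbf{P}}
\def\T{\mathbf{T}}
\def\cO{\mathcal{O}}
\let\mf\mathfrak
\let\mc\mathcal
\let\wt\widetilde
\let\wh\widehat
\let\ol\overline
\let\lbb\llbracket
\let\rbb\rrbracket
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ctimes}{\mathbin{\wh{\otimes}}}

\title{Integral automorphy of ordinary deformations}
\author{Claude}
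\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Automorphy lifting theorems usually identify a global deformation ring with a Hecke algebra only up to torsion.
Snowden removed the torsion for certain two dimensional ordinary deformations by proving that the local deformation
rings are Cohen--Macaulay.  In higher dimensions they need not be.  We give a method which ignores the singularities
of these rings and uses only those of the flagged moduli spaces lying over them.  With it we prove an integral $R=\T$
theorem for polarized ordinary deformations of any dimension, in Hida families and in each classical weight: every
ordinary deformation to a finite ring factors through the Hecke algebra.  We make the usual global hypotheses, but no
distinguishedness or genericity hypothesis at $p$.  The proof combines Bhatt's theorem on absolute integral closures
with a new local result: for odd $p$, the space of ordinary flags has F-rational special fiber, for every $p$-adic
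field and every residual representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a CM field, let $k$ be a finite field of characteristic $p$ and let $\ol{\rho}:G_F \to \GL_n(k)$ be an
irreducible polarized representation which comes from an ordinary automorphic form.  Call a polarized deformation of
$\ol{\rho}$ to a finite local ring $A$ \emph{ordinary} if each decomposition group above $p$ preserves a complete flag
of direct summands of $A^n$.  The characters by which inertia acts on the graded pieces make up its \emph{weight},
which we always keep in one irreducible component $\Spec(\Lambda)$ of weight space.  One would like to know that every
ordinary deformation is automorphic, that is, a specialization of the representation carried by Hida's Hecke algebra
$\T$.

If $\ol{\rho}$ is generic enough at $p$ then the flag is unique, the local deformation rings are smooth, and the
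Taylor--Wiles method gives results of this kind; see \cite{HT}.  In general the ordinary deformations do not form a
representable functor.  Following Kisin \cite{Kisin}, Geraghty \cite{Ger} considers the projective scheme $Z$ of
local deformations together with a flag, and takes its scheme-theoretic image $\Spec(D)$ as the local condition.  This
leads to a global ring $R^{\dag}$ and a surjection $R^{\dag} \to \T$, whose kernel is shown in \cite{Ger,Thorne} to be
nilpotent.  That settles the question for deformations in characteristic zero, but not for deformations to a
non-reduced ring.

Khare and Wintenberger \cite{KW} observed that such global rings have no torsion if the local rings are
Cohen--Macaulay.  Snowden \cite{Snowden} proved the Cohen--Macaulay property for the components of the weight two
ordinary ring of the trivial two dimensional representation, and proposed higher dimensional ordinary
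representations as the next case.  Hu and Pa\v{s}k\=unas \cite{HP} later took the same route for two dimensional
crystabelline representations of $G_{\Q_p}$.  This route is closed in general: already for $n=6$, neither $D$ nor its
normalization need be Cohen--Macaulay (Proposition~\ref{notcm}), and torsion is then unavoidable
(Remark~\ref{naive}).

In this paper we show that no ordinary deformation sees this torsion.  Let $R^{\ord}$ be the smallest quotient of the
universal deformation ring, with the diagonal characters adjoined, through which all ordinary deformations factor.
This is the usual ordinary deformation ring whenever the functor is representable.  Define $R^{\ord}_{\kappa}$ in the
same way using deformations of a fixed weight $\kappa$.  Our main result, stated precisely as Theorem~\ref{main}, is as
follows.

\begin{maintheorem}
Suppose that $p \ge 2(n+1)$, that $\zeta_p \notin F$, that $\ol{\rho}\vert_{G_{F(\zeta_p)}}$ is absolutely irreducible,
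and that the places where ramification is allowed are split over the maximal totally real subfield.  Then
$R^{\ord}=\T$, and $R^{\ord}_{\kappa}=\T_{\kappa}$ for every classical weight $\kappa$.
\end{maintheorem}

These hypotheses are those of the characteristic zero theorems that we quote.  The completions of $F$ above $p$ are
arbitrary, the residual diagonal characters may coincide or differ by the cyclotomic character, and the level need
not be minimal.

\subsection{The method in general}

Suppose that a local condition $D$ is defined as the image of a moduli space $Z$, and let $R^{\dag}$ be the
corresponding global ring.  There are four steps.
\begin{enumerate}
\item Use an automorphy lifting theorem to show that $R^{\dag}$ is finite over the weight ring, and that its
quotient by torsion is $\T$.
\item Deduce that the equations presenting $R^{\dag}$ over the local rings are part of a system of parameters.
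\item Pass to the absolute integral closure $D^+$.  After completion this is Cohen--Macaulay, by Bhatt's theorem
\cite{Bhatt}, so the torsion of $R^{\dag}$ dies there.
\item Show that the complete local rings $S$ of $Z$ are \emph{splinters}, meaning that $S \to S^+$ is pure.  The
torsion then dies already on $Z$.
\end{enumerate}
Steps (b) and (c) work for all of Kisin's potentially semistable rings of regular weight, in every dimension
(Theorem~\ref{general}).  The only local work is in (d), and it concerns $Z$, which has a functor of points, rather
than $D$.

The commutative algebra in (c) and (d) is a form of Hochster and Huneke's vanishing theorem for maps of Tor \cite{HH}.
In mixed characteristic that theorem is due to Heitmann--Ma \cite{HM} and Andr\'e \cite{Andre}, and its relation to
splinters is due to Ma \cite{Ma}.  We do not know of an earlier application to deformation rings.

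\subsection{The method in the ordinary case}

Consider first Snowden's case, where $n=2$ and both the local residual representation and the mod $p$ cyclotomic
character are trivial.  In weight two the space of flags has crystalline and Steinberg components which meet, so (d)
fails.  The remedy is to let the weight vary.  The space of flags is then a hypersurface whose tangent cone is a
quadric of rank at least four, and this is a splinter.  The equations fixing the weight are simply added to the
system of parameters in (b).

For general $n$ there is one equation for each pair of residual diagonal characters with cyclotomic ratio.  We show
that $Z$ is flat over weight space and has F-rational complete intersection special fiber (Theorem~\ref{local}).  To
do so we degenerate $Z$, in several steps, to a normal toric variety.  One step is the passage to the quadratic cone
given by the cup product, familiar from Goldman--Millson \cite{GM}; another is Knutson's degeneration of a commutator to
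a product \cite{Knutson}.  Aizenbud and Avni \cite{AA} used degenerations in a similar spirit for representation
varieties of surface groups.  Thorne \cite[\S 3]{Thorne2} studied $Z$ for trivial residual representations and local
fields of large degree, and B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP} proved that unrestricted local deformation
rings are complete intersections.

\subsection{Generalizations}

The method applies to a non-ordinary condition as soon as one has a moduli space over it whose local rings are
splinters.  Kisin's moduli of finite flat group schemes are natural candidates, but we do not treat them here.
Step (b) uses the numerical coincidence of the Taylor--Wiles method, so we obtain nothing for representations that
are not polarized.

\subsection{Plan of paper}

The commutative algebra is in \S\ref{s:alg}.  In \S\ref{s:mat} we study three spaces of triangular matrices, which
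reappear in \S\ref{s:local} as degenerations of linear sections of $Z$.  The global results are proved in
\S\ref{s:global}.

\section{Preliminary results}
\label{s:alg}

Throughout the paper $p$ is odd, and $E/\Q_p$ is a finite extension with ring of integers $\cO$, uniformizer $\varpi$
and residue field $k$.  A \emph{complete local ring} is a complete noetherian local $\cO$-algebra with residue field
$k$.  A \emph{finite ring} is a local $\cO$-algebra of finite cardinality; its residue field may be larger than $k$.
Unadorned completed tensor products are over $\cO$.

\subsection{A criterion for killing torsion}

For a domain $S$, let $S^+$ be its integral closure in an algebraic closure of its fraction field.  A noetherian domain
$S$ is a \emph{splinter} if $M \to S^+ \otimes_S M$ is injective for every $S$-module $M$.

\begin{proposition}
\label{torsion}
Let $\Lambda$ be a power series ring over $\cO$ in finitely many (possibly zero) variables.  Let $D$ and $C$ be
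$\cO$-flat complete local rings, with $D$ equidimensional and $C$ Cohen--Macaulay.  Put $P=D \ctimes C$ and
$R=P/(f_1, \ldots, f_m)$, where $f_i \in \mf{m}_P$.  Assume that $R$ is a finite $\Lambda$-algebra and that
$\dim P-m \ge \dim \Lambda$.

Let $\phi:R \to A$ be a map to a finite ring whose restriction to $D$ factors through a splinter.  Then $\phi$ kills the
$\Lambda$-torsion of $R$.
\end{proposition}

We need one lemma.  It rests on the following case of \cite[Thm.~1.1]{Bhatt}: if $D$ is an $\cO$-flat complete local
domain, then every system of parameters of $D/p$ is a regular sequence on $D^+/p$.

\begin{lemma}
\label{bigcm}
Suppose that $D$ is a domain, and let $\wh{N}$ be the $\mf{m}_P$-adic completion of $N=D^+ \otimes_D P$.  Then every
system of parameters of $P$ is a regular sequence on $\wh{N}$.
\end{lemma}

\begin{proof}
Choose systems of parameters $\varpi, x_1, \ldots, x_c$ of $C$ and $p, y_1, \ldots, y_e$ of $D$.  Since $C$ is
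Cohen--Macaulay, it is finite free over $\cO \lbb x \rbb$.  Hence $N$ is, as a $D \lbb x \rbb$-module, a finite direct
sum of copies of $D^+ \otimes_D D \lbb x \rbb$.  Each ring $D \lbb x \rbb/(x_1, \ldots, x_i)$ is flat over $D$, so
$x_1, \ldots, x_c$ is regular on $N$, and the quotient is a sum of copies of $D^+$.  By Bhatt's theorem, the system of
parameters $x, p, y$ of $P$ is regular on $N$, with non-zero quotient.  If one system of parameters is regular on a
module then all are regular on its completion \cite[Cor.~8.5.3]{BH}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{torsion}]
Let $D \to S \to A$ be the given factorization.  The kernel of $D \to S$ is prime, so it contains a minimal prime
$\mf{q}$.  Replacing $D$ by $D/\mf{q}$ and $R$ by $R/\mf{q}R$ preserves the hypotheses, and torsion maps to torsion.  We
may thus assume that $D$ is a domain.  The map $D \to S$ extends to a map $D^+ \to S^+$: the quotient of $D^+$ by a prime
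over $\ker(D \to S)$ is a domain integral over the image of $D$, and so embeds in $S^+$.

Let $g \in P$ have image in $R$ killed by a non-zero element $h \in \mf{m}_{\Lambda}$, and let $h' \in P$ lift the image
of $h$.  As $R$ is finite over $\Lambda$,
\begin{displaymath}
\dim P/(f_1, \ldots, f_m, h') \le \dim \Lambda-1 \le \dim P-(m+1).
\end{displaymath}
Thus $f_1, \ldots, f_m, h'$ is part of a system of parameters.  We have $h'g \in (f_1, \ldots, f_m)$, so
Lemma~\ref{bigcm} gives $1 \otimes g \in (f_1, \ldots, f_m)\wh{N}$.

A power of $\mf{m}_P$ maps to zero in $A$, so the map $N \to D^+ \otimes_D A$ extends to $\wh{N}$.  It kills the $f_i$,
and therefore $1 \otimes \phi(g)=0$ in $D^+ \otimes_D A$.  The same then holds in $S^+ \otimes_S A$.  Since $S$ is a
splinter, $\phi(g)=0$.
\end{proof}

\subsection{Recognizing splinters}

A local ring of characteristic $p$ is \emph{F-rational} if its parameter ideals are tightly closed.  We use the
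following standard facts about excellent rings; see \cite[\S\S 10.1, 10.3]{BH}.
\begin{itemize}
\item F-rationality passes to localizations and completions, and descends along flat local maps.
\item If $S$ is local, $s \in \mf{m}_S$ is not a zero-divisor and $S/s$ is F-rational, then $S$ is F-rational.
\item Normal affine toric varieties are F-rational, since their coordinate rings are direct summands of regular rings.
\end{itemize}

\begin{proposition}
\label{splinter}
Let $S$ be a complete local ring.  Suppose either that $S$ is regular, or that $S$ is $\cO$-flat and $S/\varpi$ is
Gorenstein and F-rational.  Then $S$ is a normal domain and a splinter.
\end{proposition}

\begin{proof}
The regular case is the direct summand theorem; see \cite{Andre}.  In the other case, put $e=\dim S$.  Ma and Schwede
\cite[\S 3]{MS} show that F-rationality of $S/\varpi$ makes $S$ BCM-rational.  This implies that $S$ is a normal domain,
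and that $H^e_{\mf{m}}(S) \to H^e_{\mf{m}}(S) \otimes_S B$ is injective for every big Cohen--Macaulay $S$-algebra $B$.
By Lemma~\ref{bigcm}, with $C=\cO$, we may take for $B$ the completion of $S^+$.  As $S$ is Gorenstein,
$H^e_{\mf{m}}(S)$ is the injective hull of $k$, and so this injectivity means that $S \to B$ is pure
\cite[Lemma~2.1]{HH}.  Hence $S \to S^+$ is pure.
\end{proof}

\subsection{Initial forms}

Call a sequence $f_1, \ldots, f_m$ in the maximal ideal of $k \lbb z \rbb=k \lbb z_1, \ldots, z_N \rbb$ \emph{good} if it
is a regular sequence with F-rational quotient.  Suppose the $z_a$ are given integer weights $w_a$, of any sign.  If the
weights of the monomials of a non-zero series are bounded below, its \emph{initial form} is the sum of its terms of least
weight.

\begin{proposition}
\label{initial}
Let $f_1, \ldots, f_m$ lie in the maximal ideal of $k \lbb z \rbb$.
\begin{enumerate}
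\item If their initial forms exist and form a regular (resp.\ good) sequence, then so do the $f_i$.
\item If their restrictions to a linear subspace form a regular (resp.\ good) sequence, then so do the $f_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $e_i$ be the least weight in $f_i$ and put
\begin{displaymath}
\wt{f}_i=s^{-e_i} f_i(s^{w_1}z_1, \ldots, s^{w_N}z_N) \in k \lbb s, z \rbb.
\end{displaymath}
Modulo $s$ these are the initial forms.  So $\wt{f}_1, \ldots, \wt{f}_m, s$ is a regular sequence, and in the good case
$k \lbb s, z \rbb/(\wt{f})$ is F-rational.  Localizing at the prime $(z)$ and completing, we find that $\wt{f}$ is a
regular sequence in $k(\!(s)\!) \lbb z \rbb$, with F-rational quotient in the good case.  Rescaling the variables by
powers of $s$ gives the same for $f$.  Now descend along the flat local map
$k \lbb z \rbb \to k(\!(s)\!) \lbb z \rbb$.

(b) The $f_i$, followed by independent linear forms cutting out the subspace, form a regular sequence.  Remove the
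linear forms one at a time, using the second fact above.
\end{proof}

\section{Moduli spaces of matrices}
\label{s:mat}

\subsection{Three spaces}

Each space below is given by a list of quadrics over $k$.  In each we single out some variables, which we call
\emph{marked}; they will correspond to directions in which the weight moves.

\emph{The space $\mc{A}$.}  Fix a partition $\{1, \ldots, N\}=I \sqcup J$.  The variables are $u_{il}$, for $i \in I$
and $i \le l \le N$, and $v_{lj}$, for $j \in J$ and $1 \le l \le j$.  Let $\mc{E}$ be the set of pairs
$(i, j) \in I \times J$ with $i<j$.  The quadrics are
\begin{displaymath}
\sum_{l=i}^j u_{il} v_{lj}, \qquad (i, j) \in \mc{E}.
\end{displaymath}
The $v_{jj}$ are marked.

\emph{The space $\mc{B}$.}  Fix elements $\gamma_1, \ldots, \gamma_n$ and $\omega \ne 1$ of an abelian group.  The
variables are the entries of two upper triangular matrices $X=(x_{il})$ and $Y=(y_{il})$ whose $(i, l)$ entries are zero
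unless $\gamma_i/\gamma_l \in \{1, \omega\}$.  The quadrics are the entries $[X, Y]_{ij}$ with $i<j$ and
$\gamma_i/\gamma_j=\omega$.  The $y_{jj}$ are marked.

\emph{The space $\mc{C}$.}  The variables are the entries of four upper triangular $n \times n$ matrices $X$, $Y$, $X'$,
$Y'$, of which $Y$ and $X'$ have zero diagonal.  The quadrics are the entries $([X, Y]+[X', Y'])_{ij}$ with $i<j$.  The
$y'_{jj}$ are marked.

\begin{theorem}
\label{matrices}
Consider any finite product of spaces of these three kinds.  Its defining quadrics form a good sequence at the origin.
Together with the marked variables they still form a regular sequence.
\end{theorem}

\subsection{A toric variety}

Keep the notation of $\mc{A}$.  Let $a(l)$ and $b(l)$ be the numbers of elements of $I$ and of $J$ that are at most
$l$, so that $a(l)+b(l)=l$.  For $e=(i, j) \in \mc{E}$ put $c=c(e)=a(i)+b(j)$.  Since $b(i)<b(j)$ and $a(i) \le a(j)$, we
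have $i \le c-1$ and $c \le j$.  We may therefore define
\begin{displaymath}
m^-_e=u_{i,c-1} v_{c-1,j}, \qquad m^+_e=u_{ic} v_{cj}, \qquad g_e=m^-_e+m^+_e.
\end{displaymath}
Any two of $i$, $j$ and $c$ determine the third.  Hence the monomials $m^-_e$ are pairwise coprime, and so are the
$m^+_e$.

\begin{lemma}
\label{toric}
The $g_e$ together with the $v_{jj}$ form a regular sequence.  The scheme $\mc{V}$ defined by the $g_e$ is a normal
affine toric variety.
\end{lemma}

\begin{proof}
Choose a term order refining the grading in which $u_{il}$ has degree $N-l$ and $v_{lj}$ has degree 0.  The leading term
of $g_e$ is $m^-_e$.  These monomials are squarefree, pairwise coprime and do not involve any $v_{jj}$.  This proves the
first statement.  It also shows that the $g_e$ are a Gr\"obner basis, and that $\mc{V}$ is reduced of pure codimension
$\#\mc{E}$.

For a set $\Omega$ of variables, let $\mc{V}_{\Omega} \subset \mc{V}$ be the locus where exactly the variables in
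$\Omega$ vanish, and let $\mc{E}_{\Omega}$ be the set of $e$ such that $g_e$ involves one of them.  Suppose
$\mc{V}_{\Omega}$ is non-empty.  Then for $e \in \mc{E}_{\Omega}$ both $m^-_e$ and $m^+_e$ involve a variable of
$\Omega$.  The remaining equations can be solved for the distinct variables $u_{ic}$, in order of increasing $c$.  Thus
$\mc{V}_{\Omega}$ is isomorphic to a torus, and has codimension
\begin{displaymath}
\#\Omega+\#\mc{E}-\#\mc{E}_{\Omega}
\end{displaymath}
in the ambient affine space.

We claim that $\#\Omega>\#\mc{E}_{\Omega}$ if $\Omega \ne \emptyset$.  We may assume $\mc{E}_{\Omega} \ne \emptyset$.
Call $l$ the \emph{level} of $u_{il}$ and of $v_{lj}$.  For each $e \in \mc{E}_{\Omega}$ pick a variable of $\Omega$
dividing $m^+_e$.  These variables are distinct, and the one picked for $e$ has level $c(e)$.  Now take
$e \in \mc{E}_{\Omega}$ with $c(e)$ minimal.  A variable of $\Omega$ dividing $m^-_e$ has level $c(e)-1$, so it was not
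picked.  This proves the claim.

It follows that $\mc{V}$ is the closure of $\mc{V}_{\emptyset}$, which is the translate of a subtorus by a $k$-point.
After rescaling the variables, the $g_e$ therefore generate a homogeneous toric ideal.  It has a squarefree initial
ideal, so $\mc{V}$ is normal \cite[Prop.~13.15]{Sturmfels}.
\end{proof}

\subsection{Degenerating the three spaces}

In the next two lemmas, \emph{degenerating} a space means replacing its quadrics by their initial forms.

\begin{lemma}
\label{deg-a}
The space $\mc{A}$ degenerates to $\mc{V}$.
\end{lemma}

\begin{proof}
Give $u_{il}$ weight $l^2+l-2l\,a(i)$ and $v_{lj}$ weight $-2l\,b(j)$.  The weight of $u_{il} v_{lj}$ is then
$(l-c)(l-c+1)-c(c-1)$, where $c=a(i)+b(j)$.  This is least exactly for $l=c-1$ and $l=c$.
\end{proof}

\begin{lemma}
\label{deg-bc}
The spaces $\mc{B}$ and $\mc{C}$ degenerate to products of spaces $\mc{A}$, compatibly with the markings.
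\end{lemma}

\begin{proof}
Give $x_{il}$ and $x'_{il}$ weight $l$, and $y_{lj}$ and $y'_{lj}$ weight $-l$.  Then $x_{il} y_{lj}$ has weight 0 while
$y_{il} x_{lj}$ has weight $j-i>0$.  The initial forms are thus $(XY)_{ij}$ for $\mc{B}$, and $(XY+X'Y')_{ij}$ for
$\mc{C}$.

In the case of $\mc{B}$, attach to a group element $\gamma$ the disjoint sets
\begin{displaymath}
I_{\gamma}=\{i : \gamma_i=\gamma\}, \qquad J_{\gamma}=\{j : \gamma_j=\gamma \omega^{-1}\}.
\end{displaymath}
For $i \in I_{\gamma}$, the variable $x_{il}$ exists exactly when $l \ge i$ lies in $I_{\gamma} \cup J_{\gamma}$.  For
$j \in J_{\gamma}$, the variable $y_{lj}$ exists exactly when $l \le j$ lies in this same set.  These variables, and the
quadrics $(XY)_{ij}$ with $(i, j) \in I_{\gamma} \times J_{\gamma}$, are those of the space $\mc{A}$ for the ordered set
$I_{\gamma} \sqcup J_{\gamma}$.  Each variable and each quadric belongs to exactly one $\gamma$.

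In the case of $\mc{C}$, take $N=2n$, let $I$ be the even and $J$ the odd numbers, and put
\begin{displaymath}
u_{2i,2l}=x_{il}, \qquad u_{2i,2l-1}=x'_{il}, \qquad v_{2l,2j-1}=y_{lj}, \qquad v_{2l-1,2j-1}=y'_{lj}.
\end{displaymath}
This is a bijection of variables, and $(XY+X'Y')_{ij}$ becomes the quadric of $\mc{A}$ indexed by $(2i, 2j-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matrices}]
Apply Lemmas~\ref{deg-bc} and~\ref{deg-a} to all factors.  We arrive at a product of varieties $\mc{V}$, which is again
a normal toric variety.  Both assertions hold for it by Lemma~\ref{toric}.  Each variable is its own initial form, so
both assertions lift by Proposition~\ref{initial}(a).
\end{proof}

\section{Local deformation rings}
\label{s:local}

\subsection{Set-up}
\label{ss:locsetup}

Let $K/\Q_p$ be an extension of degree $d$, with absolute Galois group $G$ and mod $p$ cyclotomic character $\omega$.
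We restrict characters of $G$ to $\cO_K^{\times}$ by class field theory, normalized so that the cyclotomic character
gives the norm.  Write $\cO_K^{\times} \cong \Delta \times \Z_p^d$, where $\Delta$ is the group of roots of unity.

Fix a representation $\ol{\rho}:G \to \GL_n(k)$ and characters $\ol{\chi}_1, \ldots, \ol{\chi}_n:G \to k^{\times}$.  We
assume that over $\ol{k}$ the representation is conjugate to an upper triangular one with diagonal
$(\ol{\chi}_1, \ldots, \ol{\chi}_n)$.  Fix also lifts $\theta_i:\Delta \to \cO^{\times}$ of the
$\ol{\chi}_i\vert_{\Delta}$.  This is the choice of a component of weight space; there is only one choice if
$\zeta_p \notin K$.  We define three rings.
\begin{itemize}
\item $R^{\Box}$ is the universal ring for lifts $\rho$ of $\ol{\rho}$.
\item $\Lambda$ is the universal ring for $n$-tuples of characters of $\cO_K^{\times}$ extending the $\theta_i$.  It is
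a power series ring over $\cO$ in $nd$ variables.
\item $\wt{\Lambda}$ is the universal ring for $n$-tuples of characters $\chi_i$ of $G$ lifting the $\ol{\chi}_i$ and
extending the $\theta_i$.  It is a power series ring over $\Lambda$ in $n$ variables, which record the values on a
Frobenius element.
\end{itemize}

\subsection{The scheme $Z$}

Let $Z$ be the closed subscheme of the flag variety over $R^{\Box} \ctimes \wt{\Lambda}$ defined by
\begin{displaymath}
(\rho(g)-\chi_i(g)) \Fil_i \subset \Fil_{i-1}, \qquad g \in G, \quad 1 \le i \le n,
\end{displaymath}
where $\Fil_i$ has rank $i$.  Its formation commutes with finite unramified extensions of $\cO$, and any closed point
becomes rational after such an extension.  Our main local result is the following.

\begin{theorem}
\label{local}
Let $S$ be the complete local ring of $Z$ at a $k$-point.
\begin{enumerate}
\item The ring $S$ is a complete intersection of dimension $1+n^2+dn(n+1)/2$, and is flat over $\Lambda$.
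\item The ring $S/\varpi$ is F-rational, and $S$ is a normal domain and a splinter.  The same holds for any finite
completed tensor product of such rings, attached to possibly different fields and representations.
\end{enumerate}
\end{theorem}

We prove this after finding equations for $S$.

\subsection{Equations for triangular representations}

For $i<j$, let $C^{\bullet}_{ij}$ be the complex of continuous cochains of $G$ with values in
$\wt{\Lambda}(\chi_i/\chi_j)$, and let $h^q_{ij}$ be the dimension of $H^q(G, \ol{\chi}_i/\ol{\chi}_j)$.  Call $(i, j)$
\emph{obstructed} if $\ol{\chi}_i/\ol{\chi}_j=\omega$.  By Tate duality, $h^2_{ij}$ is 1 in this case and 0 otherwise.

\begin{lemma}
\label{split}
There is a decomposition $C^q_{ij}=M^q \oplus \partial L^{q-1} \oplus L^q$, in which the differential $\partial$ is
injective on $L^q$, and $M^{\bullet}$ is a subcomplex of free modules of ranks $h^q_{ij}$ whose differentials vanish
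modulo the maximal ideal $\mf{m}$ of $\wt{\Lambda}$.
\end{lemma}

\begin{proof}
The module $C^q=C^q_{ij}$ is $\mf{m}$-adically complete.  The quotient $C^q/\mf{m}^a C^q$ consists of the locally
constant functions $G^q \to \wt{\Lambda}/\mf{m}^a$, so it is flat, hence free, over this artinian ring.  Any lift of a
basis of $C^q \otimes k$ is therefore a topological basis.  Choose a complement to the cocycles in $C^q \otimes k$, lift
a basis of it, and let $L^q$ be the closed span of the lifts.  Then $\partial$ carries this basis of $L^q$ to a lift of a
basis of the coboundaries.  So the modules $\partial L^{q-1} \oplus L^q$ form a contractible subcomplex which is a
direct summand in each degree.  Such a subcomplex has a complement $M^{\bullet}$ as a complex.  The rank of $M^q$ is
$h^q_{ij}$ and $M^{\bullet} \otimes k$ computes the cohomology, so its differentials vanish.
\end{proof}

Put $V_{ij}=M^1 \oplus \partial L^0$.  Then $V_{ij} \otimes k$ is the space of 1-cocycles for
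$\ol{\chi}_i/\ol{\chi}_j$, so $V_{ij}$ is free of rank $d+1+h^2_{ij}$ by the Euler characteristic formula.  Let
$\pr:C^2_{ij} \to M^2$ be the projection, and let $\sigma:C^2_{ij} \to L^1$ be the projection to $\partial L^1$ followed
by $\partial^{-1}$.

Let $\wt{\Lambda}[\xi]$ be the ring of polynomial functions on $\bigoplus V_{ij}$, and let $\xi_{ij}$ be the universal
element of $V_{ij}$.  Give its coordinates degree $j-i$.  By induction on $j-i$, define
\begin{displaymath}
b_{ij}=\sum_{i<l<j} c_{il} \cup c_{lj}, \qquad c_{ij}=\xi_{ij}-\sigma(b_{ij}), \qquad
f_{ij}=\partial \xi_{ij}+\pr(b_{ij}).
\end{displaymath}
These are cochains depending polynomially on $\xi$, homogeneous of degree $j-i$.  The last takes values in $M^2$.  It is
thus zero unless $(i, j)$ is obstructed, in which case we choose a basis of $M^2$ and regard $f_{ij}$ as an element of
$\wt{\Lambda}[\xi]$.  From now on, ``the $f_{ij}$'' refers to the obstructed pairs only.

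\begin{lemma}
\label{equations}
Let $A$ be a finite ring with a map from $\wt{\Lambda}$.  The upper triangular representations $G \to \GL_n(A)$ with
diagonal $(\chi_1, \ldots, \chi_n)$ correspond, functorially in $A$, to the $A$-valued zeros of the $f_{ij}$.
\end{lemma}

\begin{proof}
Write $\rho=(1+c) \cdot \mathrm{diag}(\chi_i)$, with $c$ strictly upper triangular.  The entries $c_{ij}$ lie in
$C^1_{ij} \otimes A$, and $\rho$ is a homomorphism if and only if $\partial c_{ij}+b_{ij}=0$ for all $i<j$, where $b_{ij}$
is given by the formula above.  If these equations hold for all smaller values of $j-i$, then $b_{ij}$ is a cocycle, by
the Leibniz rule and associativity of the cup product.  Hence $b_{ij}=\pr(b_{ij})+\partial \sigma(b_{ij})$.  Write
$c_{ij}=\xi_{ij}+\ell$ according to $C^1_{ij}=V_{ij} \oplus L^1$.  The equation for $(i, j)$ then says exactly that
$\ell=-\sigma(b_{ij})$ and $\partial \xi_{ij}+\pr(b_{ij})=0$.
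\end{proof}

Let $W \subset H^1(G, k)$ be the space of classes vanishing on $\Delta$.  It has dimension $d+1$ and contains the
unramified line.  The tangent space of $\wt{\Lambda}/\varpi$ is $W^n$, the vector $(t_i)$ corresponding to the characters
$\ol{\chi}_i(1+\epsilon t_i)$.  We write $\wt{\Lambda}/\varpi=k \lbb t \rbb$.  The tangent space of
$\wt{\Lambda}/\mf{m}_{\Lambda}\wt{\Lambda}$ consists of the vectors with all $t_i$ unramified.

\begin{lemma}
\label{cup}
Put $w_{ii}=t_i$, and for $i<j$ let $w_{ij}$ be the class of $\xi_{ij}$ in $H^1(G, \ol{\chi}_i/\ol{\chi}_j)$.  Up to terms
of order at least three, the image of $f_{ij}$ in $k \lbb t, \xi \rbb$ is
\begin{displaymath}
Q_{ij}=\sum_{l=i}^j w_{il} \cup w_{lj} \in H^2(G, \omega) \cong k.
\end{displaymath}
\end{lemma}

\begin{proof}
Modulo $\mf{m}$, the map $\pr$ sends a cocycle to its class.  So $\pr(b_{ij})$ contributes the terms with $i<l<j$.  The
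term $\partial \xi_{ij}$ is linear in $\xi_{ij}$ and vanishes modulo $\mf{m}$.  Along the tangent vector $(t_i)$, the
character $\chi_i/\chi_j$ is multiplied by $1+\epsilon(t_i-t_j)$, and so the differential of a cochain lifting a cocycle
$\xi$ is $\epsilon (t_i-t_j) \cup \xi$, up to $\epsilon$ times a coboundary.  By graded commutativity, the class of
$(t_i-t_j) \cup \xi_{ij}$ is $w_{ii} \cup w_{ij}+w_{ij} \cup w_{jj}$.
\end{proof}

\begin{lemma}
\label{section}
On a suitable linear subspace, the $Q_{ij}$ restrict to the quadrics of a space $\mc{B}$ or $\mc{C}$, in such a way that
all $t_i$ are unramified where the marked variables vanish.
\end{lemma}

\begin{proof}
We describe the subspace in terms of cohomology classes, and lift it to cocycles arbitrarily.  Let $e_1$ be a non-zero
unramified class.

Suppose $\omega \ne 1$, so that $W=H^1(G, k)$.  Choose $e_2 \in W$ independent of $e_1$.  By duality there are
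$e_1^*, e_2^* \in H^1(G, \omega)$ with $e_a \cup e_b^*=\delta_{ab}$.  For $i \le l$ put
\begin{displaymath}
w_{il}=\begin{cases}
x_{il} e_1+y_{il} e_2 & \text{if $\ol{\chi}_i/\ol{\chi}_l=1$,} \\
y_{il} e_1^*-x_{il} e_2^* & \text{if $\ol{\chi}_i/\ol{\chi}_l=\omega$,} \\
0 & \text{otherwise.}
\end{cases}
\end{displaymath}
A non-zero term $w_{il} \cup w_{lj}$ of $Q_{ij}$ has one factor of each of the first two kinds.  In either order it
equals $x_{il} y_{lj}-y_{il} x_{lj}$.  We obtain $\mc{B}$, with $\gamma_i=\ol{\chi}_i$.

Suppose $\omega=1$.  Then $d \ge p-1 \ge 2$, the space $H^1(G, k)$ is symplectic of dimension $d+2$, and $W$ is a
hyperplane in it.  Choose $e_1^*$ with $e_1 \cup e_1^*=1$.  The orthogonal complement of $\langle e_1, e_1^* \rangle$ has
dimension $d \ge 2$, so it contains a non-zero $e_2^* \in W$, and an $e_2$ with $e_2 \cup e_2^*=1$.  Put
\begin{displaymath}
w_{il}=x_{il} e_1+y_{il} e_1^*+x'_{il} e_2+y'_{il} e_2^*,
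\end{displaymath}
with $y_{ii}=x'_{ii}=0$, so that $w_{ii} \in W$.  We obtain $\mc{C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By Lemma~\ref{section}, Theorem~\ref{matrices} and Proposition~\ref{initial}(b), the $Q_{ij}$ form a good sequence, and
they remain a regular sequence on the subspace where all $t_i$ are unramified.  Now use Lemma~\ref{cup} and
Proposition~\ref{initial}(a), with all weights equal to 1.  We find that the $f_{ij}$ have the following property:
\begin{itemize}
\item[($\ast$)] they form a good sequence in $k \lbb t, \xi \rbb$, and a regular sequence in
$(\wt{\Lambda}/\mf{m}_{\Lambda}\wt{\Lambda}) \lbb \xi \rbb$.
\end{itemize}

Conjugate $\ol{\rho}$ so that the given point of $Z$ is the standard flag.  By Lemma~\ref{equations}, $\ol{\rho}$
corresponds to a $k$-valued zero of the $f_{ij}$; let $\eta$ be a lift of its coordinates to $\cO$.  Give the $t$
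variables weight 0 and the coordinates of $\xi_{ij}$ weight $i-j$.  As $f_{ij}$ is homogeneous, the initial form of
$f_{ij}(\xi+\eta)$ is $f_{ij}(\xi)$, in both of the rings in ($\ast$).  So the $f_{ij}(\xi+\eta)$ also have property
($\ast$).

A deformation of the standard flag is its translate by a unique lower triangular unipotent matrix congruent to 1.  Hence
$S$ is a power series ring in $n(n-1)/2$ variables over
\begin{displaymath}
\wt{\Lambda} \lbb \xi \rbb/(f_{ij}(\xi+\eta)).
\end{displaymath}
The equations form a regular sequence modulo $\mf{m}_{\Lambda}$, so $S$ is a complete intersection and is flat over
$\Lambda$ \cite[Cor.\ to Thm.~22.5]{Mat}.  Its dimension is
\begin{displaymath}
1+n(d+1)+\tbinom{n}{2}(d+1)+\tbinom{n}{2}=1+n^2+dn(n+1)/2.
\end{displaymath}
By ($\ast$), $S/\varpi$ is F-rational, and so Proposition~\ref{splinter} applies.  For a completed tensor product, take
the disjoint union of all variables and equations.  The argument is unchanged, as Theorem~\ref{matrices} allows
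products.
\end{proof}

\subsection{The ring $D$}
\label{ss:D}

Let $\Spec(D)$ be the scheme-theoretic image of $Z$ in $\Spec(R^{\Box} \ctimes \wt{\Lambda})$.  Let
$U \subset \Spec(\Lambda)$ be the open set where the $n$ universal characters of $\cO_K^{\times}$ are pairwise distinct.
Its complement has codimension at least $d$.

\begin{proposition}
\label{D}
The map $Z \to \Spec(D)$ is surjective, and is an isomorphism over $U$.  The ring $D$ is $\cO$-flat and equidimensional
of dimension $1+n^2+dn(n+1)/2$.  Over $D$, the characteristic polynomial of $\rho(g)$ is $\prod_i (X-\chi_i(g))$.
\end{proposition}

\begin{proof}
The map is proper and dominant, hence surjective.  Consider a flag over a local ring $A$ lying over $U$.  For each $j>1$
some $\chi_1(g)-\chi_j(g)$ is a unit, so $A^n/\Fil_1$ contains no non-zero $\chi_1$-eigenvector.  Thus $\Fil_1$ is the
$\chi_1$-eigenspace, and by induction the flag is unique.  Over $U$ our map is therefore a proper monomorphism, that is,
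a closed immersion.  Being scheme-theoretically dominant, it is an isomorphism there.

As $Z$ is flat over $\Lambda$, its generic points lie over $U$.  So each component of $\Spec(D)$ is the birational image
of a component of $Z$, and its dimension is given by Theorem~\ref{local} and the dimension formula.  The remaining
statements hold because $D \subset \Gamma(Z, \cO_Z)$.
\end{proof}

The next result is not needed for the main theorem.  It explains why we work with $Z$ rather than $D$.

\begin{proposition}
\label{notcm}
Suppose $d=3$, $n=6$ and $k$ is large enough.  For suitable $\ol{\rho}$ and $\ol{\chi}_i$, neither $D$ nor its
normalization is Cohen--Macaulay.
\end{proposition}

\begin{proof}
Take characters $\alpha$ and $\beta$ with $\alpha/\beta \ne 1, \omega$, so that $H^1(G, \alpha/\beta)$ has dimension 3.
An extension $\ol{\rho}$ of $\beta^{\oplus 3}$ by $\alpha^{\oplus 3}$ is given by three $3 \times 3$ matrices $A_s$.
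Consider the pairs $(H, L)$ of a plane and a line in three-space with $A_s L \subset H$ for all $s$.  They form an
intersection $\Gamma$ of three divisors of type $(1,1)$ in $\P^2 \times \P^2$.  Choose the $A_s$ so that $\Gamma$ is a
smooth curve; it has genus one by adjunction.  Take $(\ol{\chi}_i)=(\alpha, \alpha, \beta, \alpha, \beta, \beta)$.

Let $Z'$ be the image of $Z$ in the Grassmannian over $D$ under the map remembering $\Fil_3$.  On the closed fiber,
$\Fil_3$ meets $\alpha^{\oplus 3}$ in a plane $H$ and maps onto a line $L$ in $\beta^{\oplus 3}$.  It amounts to a
splitting of the induced extension of $L$ by $\alpha^{\oplus 3}/H$.  A splitting exists exactly when $(H, L) \in \Gamma$,
and is then unique.  So the reduced closed fiber of $Z'$ maps bijectively to $\Gamma$.

Let $Z \to Z'' \to Z'$ be the Stein factorization.  The closed fiber of $Z''$ has dimension one, so $H^1$ is right exact
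on coherent sheaves on $Z''$.  This fiber contains an integral curve dominating $\Gamma$, and such a curve has
$H^1(\cO) \ne 0$.  Hence $H^1(Z'', \cO_{Z''}) \ne 0$, and so $H^1(Z, \cO_Z) \ne 0$ by the Leray spectral sequence.

Let $Z_U$ be the inverse image of $U$.  By Theorem~\ref{local}, $Z$ is normal and $Z \setminus Z_U$ has codimension at
least 3.  Therefore $H^1(Z_U, \cO_Z) \ne 0$.  But $Z_U$ is also an open subscheme of $\Spec(D)$, and of its
normalization, with complement of codimension at least 3.  Such an open subscheme of an affine Cohen--Macaulay scheme
has vanishing $H^1(\cO)$.
\end{proof}

\section{Global deformation rings}
\label{s:global}

\subsection{Set-up}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and suppose that $E$ contains the images of
all embeddings of $F$.  Let $\Sigma$ be a finite set of finite places of $F^+$, containing those above $p$, all of which
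split in $F$.  For $v \in \Sigma$ fix a place of $F$ above $v$, and let $G_v$ be its decomposition group.  For
$v \mid p$ put $d_v=[F^+_v:\Q_p]$.  Let $G_{\Sigma}$ be the Galois group over $F^+$ of the maximal extension of $F$
unramified outside $\Sigma$.

As in \cite[\S 2]{CHT}, polarized representations are encoded by the group
$\mc{G}_n=(\GL_n \times \GL_1) \rtimes \Z/2$.  Fix an algebraic character $\mu:G_{\Sigma} \to \cO^{\times}$ equal to $-1$
on all complex conjugations.  Fix $\ol{r}:G_{\Sigma} \to \mc{G}_n(k)$ with multiplier $\ol{\mu}$, such that the inverse
image of the identity component corresponds to $F$.  Restricting a deformation $r$ of $\ol{r}$ to $G_F$ gives an
$n$-dimensional representation, which we denote by $\rho$.  We assume from now on:
\begin{itemize}
\item[(H1)] $\zeta_p \notin F$, and $\ol{\rho}\vert_{G_{F(\zeta_p)}}$ is absolutely irreducible.
\end{itemize}

Let $R^{\univ}$ be the universal ring for deformations of $\ol{r}$ with multiplier $\mu$.  It is topologically generated
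by the traces of $\rho$ \cite[Lemma~2.1.12]{CHT}.  Let $R_v^{\Box}$ be the universal lifting ring of
$\ol{\rho}\vert_{G_v}$, and let $R_p^{\Box}$ be the completed tensor product of these rings over $v \mid p$.  We fix a
representative of the universal deformation, which makes $R^{\univ}$ an algebra over each $R_v^{\Box}$.

Put $\delta=[F^+:\Q]\,n(n-1)/2$.  By (H1) we have $H^0(G_{\Sigma}, \ad \ol{r}(1))=0$.  The deformation ring framed at
$\Sigma$ therefore has a presentation over the completed tensor product of the $R_v^{\Box}$ with $g$ generators and
$g+\delta$ relations, for some $g$ \cite[Cor.~2.2.12, Lemma~2.3.4]{CHT}.  It is also a power series ring over
$R^{\univ}$ in $n^2 \#\Sigma$ variables.  Thus
\begin{equation}
\label{pres}
R^{\univ}=(R_p^{\Box} \ctimes C)/(f_1, \ldots, f_m), \qquad m=g+\delta+n^2 \#\Sigma,
\end{equation}
where $C$ is a power series ring in $g$ variables over the completed tensor product of the $R_v^{\Box}$ with
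$v \nmid p$.  Each of the latter rings is an $\cO$-flat complete intersection of dimension $1+n^2$
\cite[Thm.~2.5]{Shotton}.  So $C$ is $\cO$-flat and Cohen--Macaulay.

\subsection{Torsion in deformation rings}

For each $v \mid p$, let $D_v$ be an $\cO$-flat complete local $R_v^{\Box}$-algebra, equidimensional of dimension
$1+n^2+d_v n(n-1)/2+e_v$ for some $e_v \ge 0$.  Let $D$ now denote the completed tensor product of the $D_v$, and put
\begin{displaymath}
R^{\dag}=R^{\univ} \ctimes_{R_p^{\Box}} D.
\end{displaymath}

\begin{theorem}
\label{general}
Suppose that $R^{\dag}$ is finite over a power series ring $\Lambda$ over $\cO$ in $\sum e_v$ variables.  Let
$\phi:R^{\dag} \to A$ be a map to a finite ring whose restriction to $D$ factors through a splinter.
\begin{enumerate}
\item The map $\phi$ kills the $\Lambda$-torsion of $R^{\dag}$.
\item If $\phi$ factors through $R^{\dag}_{\kappa}=R^{\dag} \otimes_{\Lambda, \kappa} \cO$ for some
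$\kappa:\Lambda \to \cO$, then it kills the $\varpi$-power torsion of $R^{\dag}_{\kappa}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ring $D$ is $\cO$-flat and equidimensional \cite[Lemma~3.3]{BGHT}.  By \eqref{pres}, $R^{\dag}$ is the quotient of
$P=D \ctimes C$ by $m$ elements, and
\begin{displaymath}
\dim P=1+n^2 \#\Sigma+\delta+\textstyle\sum e_v+g=m+\dim \Lambda.
\end{displaymath}
Proposition~\ref{torsion} gives (a).  The ring $R^{\dag}_{\kappa}$ is finite over $\cO$ and is the quotient of $P$ by
$m+\sum e_v=\dim P-1$ elements.  The same proposition, with $\cO$ in place of $\Lambda$, gives (b).
\end{proof}

\begin{remark}
Taking $e_v=0$, one may use for $D_v$ any union of components of a potentially semistable lifting ring of regular weight
and arbitrary inertial type \cite[Thm.~3.3.4]{Kisin2}.  Suppose one knows that $R^{\dag}$ is finite over $\cO$ and that
the surjection $R^{\dag} \to \T$ is an isomorphism after inverting $p$.  Then a deformation to a finite ring factors
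through $\T$ whenever its restrictions above $p$ lift, with the given types, to a common regular complete local ring.
\end{remark}

\subsection{The rings $R^{\ord}$ and $\T$}

Fix an isomorphism $\iota:\ol{\Q}_p \to \mathbf{C}$.  We add a second hypothesis, in the terminology of
\cite[\S 2.1]{BGGT}:
\begin{itemize}
\item[(H2)] $p \ge 2(n+1)$, and $\ol{r}$ comes from an $\iota$-ordinary regular algebraic cuspidal polarized automorphic
representation of $\GL_n(\mathbf{A}_F)$ which is unramified outside $\Sigma$.
\end{itemize}
For each $v \mid p$ make any choice of characters $\ol{\chi}_{v,i}$ and $\theta_{v,i}$ as in \S\ref{ss:locsetup}.  We
obtain $\Lambda_v$, $\wt{\Lambda}_v$, $Z_v$ and $D_v$.  Let $\Lambda$ and $\wt{\Lambda}$ be the completed tensor products
of the $\Lambda_v$ and of the $\wt{\Lambda}_v$, and put $\wt{R}^{\univ}=R^{\univ} \ctimes \wt{\Lambda}$.  By
Proposition~\ref{D}, the $D_v$ satisfy the conditions of the previous subsection with $e_v=nd_v$.  The resulting ring
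$R^{\dag}$ is a quotient of $\wt{R}^{\univ}$.

A weight $\kappa:\Lambda \to \ol{\Z}_p$ is a collection of characters $\kappa_{v,i}$ of the local unit groups.  It is
\emph{classical} if on an open subgroup we have $\kappa_{v,i}(u)=\prod_{\tau} \tau(u)^{b_{\tau,i}}$, for integers
$b_{\tau,1}>\cdots>b_{\tau,n}$ indexed by the embeddings $\tau$ of $F_v^+$.

An \emph{ordinary deformation} to a finite ring $A$ is a map $\wt{R}^{\univ} \to A$ such that, for each $v \mid p$, the
representation $\rho\vert_{G_v}$ is conjugate under $\GL_n(A)$ to an upper triangular one with diagonal
$(\chi_{v,1}, \ldots, \chi_{v,n})$.  Let $R^{\ord}$ be the quotient of $\wt{R}^{\univ}$ by the intersection of the
kernels of all ordinary deformations.  For $\kappa:\Lambda \to \cO$, define $R^{\ord}_{\kappa}$ in the same way, using
those whose restriction to $\Lambda$ factors through $\kappa$.

Call a continuous map $x:\wt{R}^{\univ} \to \ol{\Z}_p$ \emph{classical} if its weight is classical and each
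$\rho_x\vert_{G_v}$ is triangularizable with diagonal $(\chi_{v,i})$.  Call it \emph{automorphic} if, in addition,
$\rho_x$ is attached to an $\iota$-ordinary regular algebraic cuspidal polarized automorphic representation.  Let $\T$
be the image of $\wt{R}^{\univ}$ in $\prod_x \ol{\Z}_p$, the product being over the automorphic points.  Define
$\T_{\kappa}$ similarly, using those of weight $\kappa$.

These are the usual Hecke algebras.  Indeed, $\wt{R}^{\univ}$ is topologically generated over $\Lambda$ by the traces of
Frobenius elements at split places outside $\Sigma$ and by the values of the $\chi_{v,i}$ on uniformizers.  At an
automorphic point the former are Hecke eigenvalues, and the latter are ratios of normalized $U_v$-eigenvalues
\cite[Thm.~2.4]{Thorne2}.  So $\T$ is the algebra generated by these operators on the classical ordinary cusp forms with
the given residual data and weight component, with arbitrary level at $\Sigma$.

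A stable flag at an automorphic point induces a flag of direct summands of the lattice.  Reducing modulo powers of $p$
gives ordinary deformations.  We thus have surjections $R^{\ord} \to \T$ and $R^{\ord}_{\kappa} \to \T_{\kappa}$.

\subsection{An $R=\T$ theorem}

\begin{theorem}
\label{main}
Assume \textup{(H1)} and \textup{(H2)}.
\begin{enumerate}
\item The map $R^{\ord} \to \T$ is an isomorphism of finite torsion-free $\Lambda$-algebras.
\item For every classical weight $\kappa:\Lambda \to \cO$, the map $R^{\ord}_{\kappa} \to \T_{\kappa}$ is an isomorphism
of finite flat $\cO$-algebras.
\end{enumerate}
In particular, every ordinary deformation to a finite ring factors through $\T$, and through $\T_{\kappa}$ if it has
classical weight $\kappa$.
\end{theorem}

We use three known results, all valid under (H1) and (H2).
\begin{itemize}
\item[(A1)] Every classical point is automorphic \cite[Thm.~2.4.1]{BGGT}.
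\item[(A2)] Let $\kappa$ be a classical weight which is algebraic on the whole unit groups.  For $v \mid p$, let
$R_v^{\mathrm{ss}}$ be the reduced $\cO$-flat quotient of $R_v^{\Box}$ whose $\ol{\Q}_p$-points are the lifts having a
stable flag of weight $\kappa$.  Then the corresponding quotient $R^{\mathrm{ss}}$ of $R^{\univ}$ is finite over $\cO$
\cite[Thm.~2.4.2]{BGGT}.
\item[(A3)] If $x$ is automorphic, then no non-zero class in $H^1(G_{\Sigma}, \ad r_x)[1/p]$ is de Rham at all places
above $p$ \cite[Thm.~A]{Allen}.
\end{itemize}
The first two are due to Geraghty and Thorne.  The third requires $\ol{\rho}(G_{F(\zeta_p)})$ to be adequate, which
follows from our hypotheses by the appendix to \cite{Thorne}.  Hypothesis (H2) enters only through these three
statements.

\begin{lemma}
\label{finite}
The ring $R^{\dag}$ is finite over $\Lambda$.
\end{lemma}

\begin{proof}
The roots of unity in $F_v^+$ form a cyclic group, whose character group is generated by any embedding $\tau$.  We can
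therefore choose $\kappa:\Lambda \to \cO$ as in (A2).  By Theorem~\ref{local}, the fiber of $Z_v$ over $\kappa$ is flat
over $\cO$, so the closed points of its generic fiber are dense in it.  Its image in $\Spec(R_v^{\Box})$ thus lies in
the closed set $\Spec(R_v^{\mathrm{ss}})$.  As $Z_v \to \Spec(D_v)$ is surjective, the same is true for the fiber of
$\Spec(D_v)$ over $\kappa$.

Let $B$ be the quotient of $R^{\dag}/\mf{m}_{\Lambda} R^{\dag}$ by a prime ideal.  By the above, $R^{\univ} \to B$ factors
through $R^{\mathrm{ss}}/\varpi$.  This ring is artinian by (A2), so the image of $R^{\univ}$ is $k$.  By the last part
of Proposition~\ref{D}, the values of the $\chi_{v,i}$ in $B$ are roots of the characteristic polynomials of
$\ol{\rho}\vert_{G_v}$, and so lie in $k$ too.  Hence $B=k$.  Thus $R^{\dag}/\mf{m}_{\Lambda} R^{\dag}$ is artinian, which
proves the lemma.
\end{proof}

\begin{lemma}
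\label{etale}
Let $\kappa$ be a classical weight and let $E_{\kappa}$ be the corresponding residue field of $\Lambda[1/p]$.  Then
$R^{\dag} \otimes_{\Lambda} E_{\kappa}$ is a finite product of fields, and all of its points are automorphic.
\end{lemma}

\begin{proof}
The algebra is finite over $E_{\kappa}$ by Lemma~\ref{finite}.  For each $v$ the characters $\kappa_{v,i}$ are distinct.
By Proposition~\ref{D}, a point of the algebra with values in any ring therefore lifts to each $Z_v$, that is, it has
stable flags with diagonal $(\chi_{v,i})$.  In particular, a point $x$ with values in a finite extension $E'$ is
classical, and hence automorphic by (A1).

Consider an $E'[\epsilon]$-point above $x$.  The graded pieces of its flags are de Rham, as they are unramified twists
of those at $x$.  Their Hodge--Tate weights are strictly ordered at every embedding, in the direction for which all
extensions are de Rham \cite[Prop.~1.28]{Nekovar}.  By (A3) the deformation of $r_x$ is trivial.  So its traces lie in
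$E'$, and $R^{\univ}$ maps into $E'$.

Write the diagonal characters at $v$ as $\chi_i(1+\epsilon a_i)$, with $\chi_i$ those at $x$ and $a_i$ unramified.
Taking the trace gives $\sum_i \chi_i a_i=0$.  Restrict this identity to a coset of inertia and use the linear
independence of the $\kappa_{v,i}$; we find that all $a_i$ vanish.  Thus the tangent space at $x$ is zero.
\end{proof}

\begin{lemma}
\label{factor}
Every ordinary deformation $\wt{R}^{\univ} \to A$ factors through $R^{\dag}$, and the induced map $D \to A$ factors
through a splinter.
\end{lemma}

\begin{proof}
Let $\cO'/\cO$ be the unramified extension with the same residue field as $A$, so that $A$ is an $\cO'$-algebra.  A
choice of flag at $v$ gives an $A$-point of $Z_v \otimes \cO'$.  It factors through the complete local ring $S_v$ at a
rational closed point.  This gives maps $D_v \to S_v \to A$, and proves the first claim.  The map $D \to A$ factors
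through the completed tensor product of the $S_v$ over $\cO'$, which is a splinter by Theorem~\ref{local}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $R'$ be the quotient of $R^{\dag}$ by its $\Lambda$-torsion, and let $R'_{\kappa}$ be the quotient of
$R^{\dag}_{\kappa}$ by its $\varpi$-power torsion.  By Lemmas~\ref{finite} and~\ref{factor}, Theorem~\ref{general}
applies to every ordinary deformation.  We obtain surjections
\begin{displaymath}
R' \to R^{\ord} \to \T, \qquad R'_{\kappa} \to R^{\ord}_{\kappa} \to \T_{\kappa},
\end{displaymath}
and it remains to show that the composites are injective.  For the second, this is immediate from Lemma~\ref{etale}.

For the first, choose a non-zero $h \in \Lambda$ such that $R'[1/h]$ is free over $\Lambda[1/h]$.  By
Lemma~\ref{etale}, an element of the kernel vanishes in $R' \otimes_{\Lambda} E_{\kappa}$ for every classical $\kappa$.
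Its coordinates in a basis thus vanish at all classical weights where $h \ne 0$.  These weights are Zariski dense in
$\Spec(\Lambda)$, because the twists of one classical weight by the finite order characters trivial on roots of unity
are already dense.  So the element is zero in $R'[1/h]$, and hence in $R'$.
\end{proof}

\begin{remark}
\label{naive}
One cannot replace $R^{\ord}_{\kappa}$ by $R^{\dag}_{\kappa}$ in the theorem.  Write $R^{\dag}_{\kappa}=P/\mf{a}$ as in
the proof of Theorem~\ref{general}, so that $(\mf{a}, \varpi)$ is a parameter ideal of $P$.  By Lemma~\ref{etale} and the
associativity formula for multiplicities, its multiplicity is the $\cO$-rank of $R^{\dag}_{\kappa}$.  Its colength is
$\dim_k R^{\dag}_{\kappa}/\varpi$.  These numbers agree if and only if $P$ is Cohen--Macaulay \cite[Thm.~17.11]{Mat}.
Since $P$ is flat over each $D_v$, the ring $R^{\dag}_{\kappa}$ has non-zero torsion as soon as one $D_v$ is as in
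Proposition~\ref{notcm}.  The two rings differ in the order of two operations: $R^{\dag}_{\kappa}$ forgets the flag
before the global equations are imposed, and $R^{\ord}_{\kappa}$ forgets it afterwards.
\end{remark}

\begin{thebibliography}{BGGT}

\bibitem[AA]{AA}
A.~Aizenbud and N.~Avni, \emph{Representation growth and rational singularities of the moduli space of local systems.}
Invent.\ Math.\ {\bf 204} (2016), 245--316.

\bibitem[Al]{Allen}
P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups.}
Duke Math.\ J.\ {\bf 165} (2016), 2407--2460.

\bibitem[An]{Andre}
Y.~Andr\'e, \emph{La conjecture du facteur direct.} Publ.\ Math.\ IH\'ES {\bf 127} (2018), 71--93;
\emph{Weak functoriality of Cohen--Macaulay algebras.} J.\ Amer.\ Math.\ Soc.\ {\bf 33} (2020), 363--380.

\bibitem[B]{Bhatt}
B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures.} arXiv:2008.08070.

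\bibitem[BGGT]{BGGT}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight.}
Ann.\ of Math.\ (2) {\bf 179} (2014), 501--609.

\bibitem[BGHT]{BGHT}
T.~Barnet-Lamb, D.~Geraghty, M.~Harris and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy
II.} Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 47} (2011), 29--98.

\bibitem[BH]{BH}
W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings.} Revised edition, Cambridge University Press, 1998.

\bibitem[BIP]{BIP}
G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\=unas, \emph{On local Galois deformation rings.}
Forum Math.\ Pi {\bf 11} (2023), e30.

\bibitem[CHT]{CHT}
L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois
representations.} Publ.\ Math.\ IH\'ES {\bf 108} (2008), 1--181.

\bibitem[G]{Ger}
D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations.}
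Math.\ Ann.\ {\bf 373} (2019), 1341--1427.

\bibitem[GM]{GM}
W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler
manifolds.} Publ.\ Math.\ IH\'ES {\bf 67} (1988), 43--96.

\bibitem[HH]{HH}
M.~Hochster and C.~Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras.}
Adv.\ Math.\ {\bf 113} (1995), 45--117.

\bibitem[HM]{HM}
R.~Heitmann and L.~Ma, \emph{Big Cohen--Macaulay algebras and the vanishing conjecture for maps of Tor in mixed
characteristic.} Algebra Number Theory {\bf 12} (2018), 1659--1674.

\bibitem[HP]{HP}
Y.~Hu and V.~Pa\v{s}k\=unas, \emph{On crystabelline deformation rings of $\mathrm{Gal}(\ol{\Q}_p/\Q_p)$.}
With an appendix by J.~Shotton.  Math.\ Ann.\ {\bf 373} (2019), 421--487.

\bibitem[HT]{HT}
H.~Hida and J.~Tilouine, \emph{Symmetric power congruence ideals and Selmer groups.}
J.\ Inst.\ Math.\ Jussieu {\bf 19} (2020), 1521--1572.

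\bibitem[K]{Kisin}
M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity.}
Ann.\ of Math.\ (2) {\bf 170} (2009), 1085--1180.

\bibitem[K2]{Kisin2}
M.~Kisin, \emph{Potentially semi-stable deformation rings.} J.\ Amer.\ Math.\ Soc.\ {\bf 21} (2008), 513--546.

\bibitem[Kn]{Knutson}
A.~Knutson, \emph{Some schemes related to the commuting variety.} J.\ Algebraic Geom.\ {\bf 14} (2005), 283--294.

\bibitem[KW]{KW}
C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture. II.} Invent.\ Math.\ {\bf 178} (2009), 505--586.

\bibitem[Ma]{Ma}
L.~Ma, \emph{The vanishing conjecture for maps of Tor and derived splinters.}
J.\ Eur.\ Math.\ Soc.\ {\bf 20} (2018), 315--338.

\bibitem[Mat]{Mat}
H.~Matsumura, \emph{Commutative ring theory.} Cambridge University Press, 1986.

\bibitem[MS]{MS}
L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras.}
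Duke Math.\ J.\ {\bf 170} (2021), 2815--2890.

\bibitem[N]{Nekovar}
J.~Nekov\'a\v{r}, \emph{On $p$-adic height pairings.} S\'eminaire de Th\'eorie des Nombres, Paris, 1990--91,
Progr.\ Math.\ 108, Birkh\"auser, 1993, 127--202.

\bibitem[Sh]{Shotton}
J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l \ne p$.} Duke Math.\ J.\ {\bf 167} (2018), 603--678.

\bibitem[Sn]{Snowden}
A.~Snowden, \emph{Singularities of ordinary deformation rings.} Math.\ Z.\ {\bf 288} (2018), 759--781; arXiv:1111.3654.

\bibitem[St]{Sturmfels}
B.~Sturmfels, \emph{Gr\"obner bases and convex polytopes.} University Lecture Series 8, Amer.\ Math.\ Soc., 1996.

\bibitem[T]{Thorne}
J.~Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image.}
With an appendix by R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne.
J.\ Inst.\ Math.\ Jussieu {\bf 11} (2012), 855--920.

\bibitem[T2]{Thorne2}
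J.~Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations.}
J.\ Amer.\ Math.\ Soc.\ {\bf 28} (2015), 785--870.

\end{thebibliography}
\end{document}
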